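\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\capa}{cap}

\begin{document}
\setlength\parindent{0pt}
\advance\parskip4pt

\title{T-Embeddings with Prescribed Convex Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A t-embedding of a weighted plane bipartite graph is a tiling of a polygon by
convex black and white tiles, dual to the graph, in which the side lengths
encode the weights and the white angles at each inner vertex add up to~$\pi$.
Kenyon, Lam, Ramassamy and Russkikh constructed t-embeddings in a prescribed
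convex quadrilateral. For polygons with more sides they obtained a solution of
the underlying equations, but not an embedding.

We settle the problem for all convex polygons, flat vertices included. A
t-embedding exists if and only if the obvious linear conditions on its angles
can be met. This does not depend on the weights and can be tested in polynomial
time. When the conditions can be met, \emph{every} solution of the equations is
an embedding, as in Tutte's spring theorem. The number of t-embeddings, counted
with multiplicity, is then the beta invariant of a matroid defined by the
matchings of the graph. The proof adapts the angle count with which Aerts and
Felsner stretch flat angle assignments.
\end{abstract}

\section{Introduction}\label{intro}

This paper is about a boundary value problem for drawings of weighted plane
bipartite graphs. Tutte's theorem~\cite{Tutte} says that for any positive
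weights on a 3-connected plane graph, and any strictly convex polygon for its
outer face, the equilibrium equations produce a plane drawing. In the dimer
model the role of Tutte drawings is played by t-embeddings. They were
introduced by Kenyon, Lam, Ramassamy and Russkikh~\cite{KLRR} as the centers of
circle patterns, and by Chelkak, Laslier and Russkikh~\cite{CLR1} as a setting
for discrete complex analysis. Our goal is the counterpart of Tutte's theorem
for t-embeddings.

The case of a convex quadrilateral is~\cite[Theorem~2]{KLRR};
see~\cite{Gal2} for a correction of its non-degeneracy hypothesis. For longer
outer cycles, \cite[Section~3.4]{KLRR} provides a solution of the equations, a
so-called Coulomb gauge, and leaves open whether the resulting drawing is
plane; see also~\cite{BNR1}. Galashin~\cite{Gal1,Gal2} proved that every
non-degenerate weighted graph has a t-embedding in \emph{some} polygon. He
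describes the locally injective solutions by sign and winding conditions on
their boundary values. Basok, Laslier and Russkikh~\cite{BLR} construct
t-embeddings from stationary measures on T-graphs. Perfect
t-embeddings~\cite{CLR2} obey a different boundary condition, in which the
polygon is one of the unknowns. For them planarity is known to follow from the
boundary condition~\cite[Theorem~4.1]{CLR2}, and Berggren, Nicoletti and
Russkikh~\cite{BNR2} used symmetry to construct examples in a regular hexagon.
To the best of our knowledge, the problem with an arbitrary prescribed convex
polygon has remained open.

We now fix the setting. Throughout, $G=(V,E)$ is a finite, simple, connected
bipartite graph with black and white vertices, embedded in a closed disk. It
meets the boundary circle in $N\ge3$ vertices $t_1,\dots,t_N$ of degree one,
listed counterclockwise. These are the \emph{terminals}. All other vertices are
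\emph{proper} and have degree at least three. The edge $e_j$ at $t_j$ is a
\emph{leg}; its black end is $b_j$ and its white end is $w_j$. Every edge $e$
has a weight $\nu(e)>0$.

The graph cuts the disk into \emph{inner faces} and $N$ \emph{boundary faces}
$u_1,\dots,u_N$, where $u_j$ lies between $t_{j-1}$ and $t_j$. These faces are
the vertices of the dual $G^*$. The outer cycle of $G^*$ is $u_1,\dots,u_N$.
The bounded faces of $G^*$ are the \emph{tiles}. They correspond to the proper
vertices of $G$ and inherit their colors.

A \emph{polygon} $P$ is a simple polygon with vertices $P_1,\dots,P_N\in\CC$ in
counterclockwise order. It has sides $p_j=P_{j+1}-P_j$ and interior angles
$\theta_j$. It is \emph{convex} if all $\theta_j\le\pi$ and \emph{strictly
convex} if all $\theta_j<\pi$. A vertex with $\theta_j=\pi$ is \emph{flat}.

\begin{definition}[T-Embedding]\label{d_temb}
A \emph{t-embedding} of $(G,\nu)$ in $P$ is a plane straight line drawing of
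$G^*$, with $u_j$ placed at $P_j$, such that
\begin{itemize}
\item[-] every tile is a strictly convex polygon,
\item[-] at every inner vertex the angles of the white tiles add up to $\pi$,
and
\item[-] there is a function $r:V\to\RR_{>0}$ such that the dual of each edge
$bw$ has length $r(b)\,\nu(bw)\,r(w)$.
\end{itemize}
\end{definition}

In Section~\ref{conditions} we define angle assignments, which record the
linear conditions on the angles of a t-embedding. For convex $P$ we prove the
following.
\begin{itemize}
\item If $(G,P)$ has an angle assignment, then for all weights every Coulomb
gauge with boundary $P$ is a t-embedding (Theorem~\ref{t_tutte}).
\item In that case t-embeddings in $P$ exist for all weights. Their number,
counted with multiplicity, depends on $G$ alone (Theorem~\ref{t_main}).
\item If $G$ has a t-embedding for some weights in some polygon, then it has
one for all weights in every strictly convex polygon
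(Corollary~\ref{c_strict}).
\end{itemize}

The method comes from the work of Aerts and Felsner~\cite{AF} on straight line
triangle representations. They extract an assignment of angles from a drawing
and write down harmonic equations with arbitrary positive parameters. Then they
show that a good assignment forces the solution to be a plane drawing. The
central step is a double count of unsigned angles that Euler's formula makes
tight; they credit the underlying ideas to Rote, Fusy and \'E.~Colin de
Verdi\`ere. A related count is used in~\cite{GGT}. Our equations are quadratic
on the boundary and have many solutions, and we cannot exclude degeneracies
before counting. We therefore count first, giving rotating artificial
directions to the edges of length zero, and derive non-degeneracy from the
tightness of the count.

Some other ingredients are also borrowed. Linear angle conditions as a
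criterion for existence are familiar from circle patterns~\cite{Rivin,BS}. Up
to conventions at the boundary, condition (C$_s$) below is Galashin's
non-degeneracy condition~\cite{Gal2}, and the matroid is Postnikov's
positroid~\cite{Post}. Counting the algebraic solutions for a generic polygon
is a direct application of~\cite{Var,OT}, for which we claim no novelty;
compare~\cite[Section~9]{Gal1}.

Section~\ref{applications} specializes the results to the graphs considered
in~\cite{KLRR} and shows that convexity cannot be dropped. It also gives a
polynomial time test for the graphs of locally flat crease patterns on a convex
sheet of paper.

\section{Necessary and Sufficient Conditions}\label{conditions}

A \emph{corner} at a proper vertex $v$ is a triple $c=(v',v,v'')$, where $v''$
follows $v'$ in the counterclockwise order of the neighbors of $v$. We call
$v'$ and $v''$ the \emph{ends} of $c$, and we give $c$ the color of $v$. The
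corners lying in a face of $G$ are the triples of consecutive vertices of its
boundary walk. For an inner face this walk is closed. For $u_j$ it runs from
$t_{j-1}$ to $t_j$.

We partition the corners into \emph{groups}. Each inner face contributes two
groups, its white corners and its black corners, and both have \emph{capacity}
$\pi$. The corners of $u_j$ form one group of capacity~$\theta_j$. Suppose $G$
has $n_0$ proper vertices and $m_0$ edges other than legs. By Euler's formula
it has $m_0-n_0+1$ inner faces. Since $\sum_j\theta_j=(N-2)\pi$, we get
\begin{equation}\label{eq:euler}
\sum_{v\text{ proper}}(\deg v-2)\pi=(2m_0+N-2n_0)\pi=\sum_{g\text{ group}}\capa(g).
\end{equation}

\begin{definition}[Angle Assignment]
An \emph{angle assignment} for $(G,P)$ is a map $a$ from the corners to the
open interval $(0,\pi)$ such that
\begin{itemize}
\item[(C$_v$)] the values at each proper vertex $v$ add up to $(\deg v-2)\pi$,
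\item[(C$_g$)] the values in each group $g$ add up to $\capa(g)$.
\end{itemize}
\end{definition}

The angles of a t-embedding in $P$ form an angle assignment. To prove the
converse we will pass information from tile to tile through the groups.

\begin{lemma}\label{l_conn}
Call two proper vertices linked if they have corners in a common group. Any two
proper vertices are connected by a sequence of links.
\end{lemma}
\begin{proof}
Consider the equivalence classes generated by links. If both ends of a corner
are proper, then they have the same color and share a face, so they are linked.
Hence all neighbors of a proper vertex without a leg lie in one class. If one
end of a corner at $v$ is a terminal and the other is proper, then the proper
end is linked to $v$ through a boundary face. Hence, if $v$ has a leg, all its
proper neighbors lie in the class of $v$.

This last property passes from a vertex $v$ to a proper neighbor $v'$ without a
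leg. Indeed, the neighbors of $v'$ lie in the class of $v$, which is the class
of $v'$. As $G$ is connected, all proper vertices have the property, and there
is only one class.
\end{proof}

Fix \emph{Kasteleyn signs} $s:E\to\{\pm1\}$. This means that the product of the
signs along the boundary walk of an inner face of length $2m$ is $(-1)^{m+1}$.
Such signs exist for every plane bipartite graph~\cite{Kast,LP}. Let
$K(e)=s(e)\nu(e)$. For a function $\Phi:V\to\CC^*$ define
\[
\rho_\Phi(v',v,v'')=-\frac{K(vv')\,\Phi(v')}{K(vv'')\,\Phi(v'')}
\qquad\text{and}\qquad
d_j(\Phi)=\chi_j\,K(e_j)\,\Phi(b_j)\,\Phi(w_j),
\]
where $\chi_j=1$ if $t_j$ is black and $\chi_j=-1$ if $t_j$ is white. We use
$d_j$ also for functions with zeros.

\begin{lemma}\label{l_prod}
The product of $\rho_\Phi$ over a group of an inner face is a negative real
number. The product over the group of $u_j$ is $-d_{j-1}(\Phi)/d_j(\Phi)$.
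\end{lemma}
\begin{proof}
A group of an inner face of length $2m$ has $m$ corners. In the product the
values of $\Phi$ cancel and each edge of the walk occurs once. So the product
is real with sign $(-1)^m(-1)^{m+1}$.

Let $x_0=t_{j-1},x_1,\dots,x_{q+1}=t_j$ be the walk of $u_j$. The product
telescopes to
\[
(-1)^q\,\frac{K(e_{j-1})\,\Phi(x_0)\,\Phi(x_1)}{K(e_j)\,\Phi(x_q)\,\Phi(x_{q+1})},
\]
and $\chi_{j-1}\chi_j=(-1)^{q+1}$.
\end{proof}

The inner faces generate the cycle space of $G$, which gives the following
standard fact.
\begin{itemize}
\item[($*$)] If $z:E\to\CC^*$ has alternating product $1$ around every inner
face, then $z(bw)=\Phi(b)\Phi(w)$ for some $\Phi:V\to\CC^*$. This $\Phi$ is
unique up to \emph{rescaling}, that is, up to multiplying the black values by a
constant and the white values by its inverse.
\end{itemize}

\begin{proposition}\label{p_nec}
Let $a$ be an angle assignment for $(G,P)$, where $P$ is any polygon. Then
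there is a function $\Phi_0:V\to\CC^*$ with $\Arg\rho_{\Phi_0}(c)=a(c)$ for all
corners $c$. Moreover, $G$ satisfies the following surplus condition.
\begin{itemize}
\item[{\rm (C$_s$)}] Every non-empty set $X$ of proper vertices of one color
has at least $|X|+2$ neighbors, terminals included.
\end{itemize}
\end{proposition}
\begin{proof}
At each proper white vertex $w$ choose numbers $z(e)$ of modulus one on the
incident edges, such that for each corner $c=(b,w,b')$ the quotient
$-K(wb)z(wb)/\bigl(K(wb')z(wb')\bigr)$ has argument $a(c)$. The product of
these quotients around $w$ is always $(-1)^{\deg w}$, so (C$_v$) makes the
choice possible. Put $z=1$ on the remaining legs. By (C$_g$), and by
Lemma~\ref{l_prod} for $\Phi\equiv1$, the function $z$ satisfies the hypothesis
of~($*$). Take the black values of $\Phi_0$ from~($*$). They give the required
arguments at all white corners. The white values are obtained in the same way
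from the black corners.

For (C$_s$) let $H$ be the plane graph formed by the edges incident to $X$, and
let $X'$ be the set of neighbors of $X$. We may assume that $H$ is connected.
The corners of $H$ at vertices of $X$ are corners of $G$. Every face of $H$,
including the unbounded one, contains such a corner. The product of
$\rho_{\Phi_0}$ over these corners in one face is real, because the values of
$\Phi_0$ cancel. So their angles add up to a positive multiple of $\pi$.
Summing over the faces of $H$ and using (C$_v$) and Euler's formula, we obtain
\[
|E(H)|-2|X|\ \ge\ |E(H)|-|X|-|X'|+2 .\qedhere
\]
\end{proof}

Next come the equations of~\cite{KLRR}. They are the dimer form of the harmonic
equations of a T-graph~\cite{KS}, imposed for both colors and coupled along the
boundary.

\begin{definition}[Coulomb Gauge]
A \emph{Coulomb gauge} with boundary $P$ is a function $F:V\to\CC$, taken up to
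rescaling, such that
\begin{align}
\sum_{v'\sim v}K(vv')\,F(v')&=0 &&\text{for every proper vertex } v,\label{eq:lin}\\
d_j(F)&=p_j &&\text{for } j=1,\dots,N.\label{eq:bd}
\end{align}
\end{definition}

Orient the dual of an edge $bw$ so that $w$ is on its left, and assign to it
the vector $K(bw)F(b)F(w)$. By~\eqref{eq:lin} every tile closes up. So the
vectors define a straight line drawing $T_F$ of $G^*$, and by~\eqref{eq:bd} we
may place each $u_j$ at $P_j$. The function $F$ may have zeros, and so far
nothing prevents $T_F$ from having crossings or degenerate tiles.

\begin{proposition}\label{p_gauge}
Every t-embedding of $(G,\nu)$ in $P$ equals $T_F$ for exactly one Coulomb
gauge~$F$.
\end{proposition}
\begin{proof}
Let $D(e)$ be the vector of the dual of $e$, oriented as above. The angle at a
corner $(v',v,v'')$ is the argument of $-D(vv')/D(vv'')$. The alternating
product of $D/K$ around an inner face is positive by the angle condition and
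Lemma~\ref{l_prod}. It has modulus one by the condition on the lengths.
Now~($*$) yields $F$. Equations~\eqref{eq:lin} hold because the tiles close up,
and~\eqref{eq:bd} holds because the boundary is $P$.
\end{proof}

For $\Phi:V\to\CC^*$ let $a_\Phi(c)=|\Arg\rho_\Phi(c)|\in[0,\pi]$ be the
unsigned angle at $c$. Let $v$ be a proper vertex with neighbors
$v_1,\dots,v_d$ in counterclockwise order. The \emph{tour} of $v$ is the closed
path on the unit circle that visits the directions of the numbers
$K(vv_i)\Phi(v_i)$ in this order, along shortest arcs. Its length is the sum of
$\pi-a_\Phi(c)$ over the corners at $v$.

A closed path of length $L$ and winding number zero stays in an arc of length
$L/2$. In particular, a tour shorter than $2\pi$ lies in an open half circle.
Therefore
\begin{equation}\label{eq:tour}
\text{a tour has length at least $2\pi$ if some of the numbers $K(vv_i)\Phi(v_i)$ add up to zero.}
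\end{equation}
The following lemma is our version of the angle count in~\cite{AF}.

\begin{lemma}\label{l_count}
Let $P$ be convex and let $\Phi:V\to\CC^*$ satisfy $d_j(\Phi)=p_j$ for all $j$.
If every tour has length at least $2\pi$, then every tour has length exactly
$2\pi$, and $a_\Phi$ satisfies {\rm(C$_v$)} and {\rm(C$_g$)}.
\end{lemma}
\begin{proof}
By assumption the values of $a_\Phi$ at $v$ add up to at most $(\deg v-2)\pi$.
By Lemma~\ref{l_prod} the signed angles $\Arg\rho_\Phi$ in a group $g$ add up
to $\capa(g)$ modulo $2\pi$. Convexity gives $0<\capa(g)\le\pi$, so the
unsigned angles in $g$ add up to at least $\capa(g)$. Hence
\[
\sum_g\capa(g)\ \le\ \sum_c a_\Phi(c)\ \le\ \sum_v(\deg v-2)\pi .
\]
By~\eqref{eq:euler} all the inequalities used are equalities.
\end{proof}

We are ready for the analogue of Tutte's theorem.

\begin{theorem}\label{t_tutte}
Let $P$ be a convex polygon and suppose that $(G,P)$ has an angle assignment.
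Then for all weights $\nu$ and every Coulomb gauge $F$ with boundary $P$, the
drawing $T_F$ is a t-embedding of $(G,\nu)$ in $P$.
\end{theorem}
\begin{proof}
Fix an angle assignment $a$ and a function $\Phi_0$ as in
Proposition~\ref{p_nec}. We proceed in six steps.

1.\ \textit{Filling in the Zeros.}
Let $Z=\{v:F(v)=0\}$. Since $p_j\ne0$, no end of a leg is in $Z$. For
$|\omega|=1$ let $F_\omega$ agree with $F$ outside $Z$ and with $\omega\Phi_0$
on $Z$. Write $a_\omega$ for its unsigned angles. If all neighbors of a proper
vertex $v$ are in $Z$, then $a_\omega=a$ at $v$, and the tour of $v$ has length
$2\pi$. Otherwise it has length at least $2\pi$ by~\eqref{eq:lin}
and~\eqref{eq:tour}. So Lemma~\ref{l_count} applies to $F_\omega$ for
\emph{every} $\omega$.

Call a corner \emph{mixed} if exactly one of its ends is in $Z$. At a mixed
corner $\rho_{F_\omega}$ is a constant multiple of $\omega$ or of
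$\omega^{-1}$. Hence $a_\omega$ vanishes there for some $\omega$, and its mean
over all $\omega$ is $\pi/2$.

2.\ \textit{Full Vertices.}
Call a proper vertex $v$ \emph{full} if the numbers $K(vv')F(v')$, $v'\sim v$,
span $\CC$ over $\RR$. As they add up to zero, the directions of the non-zero
ones then lie in no closed half circle.

Suppose $a_\omega(c)=0$ at a corner of a full vertex. Then one step of the tour
joins two antipodal points. The rest of the tour joins the same points and has
length $\pi$, so it stays in a closed half circle. This is a contradiction.
Thus all angles at a full vertex are positive for all $\omega$. In particular a
full vertex has no mixed corner, and hence no neighbor in $Z$.

3.\ \textit{Full Vertices Exhaust their Groups.}
Let $g$ be a group that contains a corner of a full vertex or has capacity less
than $\pi$. By (C$_g$) and Step~2, for every $\omega$,
\begin{equation}\label{eq:less}
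\text{the corners of $g$ at vertices that are not full have total angle less than }\pi .
\end{equation}
We claim that these corners all have angle zero.

The corners of one color in $g$ form a chain in which consecutive corners share
an end. In an inner face the chain is closed, and it contains a corner of a
full vertex, whose ends are outside~$Z$. In a boundary face the chain starts
and stops at ends of legs, which are outside $Z$. In both cases, if some corner
of the chain has an end in $Z$, then the chain has two mixed corners. Their
mean angles add up to $\pi$, contrary to~\eqref{eq:less}.

So no corner of $g$ has an end in $Z$. At a vertex that is not full, such a
corner has angle $0$ or $\pi$, and~\eqref{eq:less} excludes $\pi$. This proves
the claim.

4.\ \textit{No Degenerate Tile.}
Let $S$ be the set of full vertices. Some angle $\theta_j$ is less than $\pi$,
and Step~3 for the group of $u_j$ shows that $S\ne\emptyset$. Let $Q$ be the
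set of groups containing a corner at a vertex of $S$. Step~3, together with
(C$_v$) and (C$_g$) for $a_\omega$, gives
\[
\sum_{v\in S}(\deg v-2)\pi=\sum_{g\in Q}\capa(g).
\]
Now read this identity in terms of $a$. It says that $a$ adds up to zero over
those corners in groups of $Q$ that are not at vertices of $S$. Since $a$ is
positive, there are no such corners. By Lemma~\ref{l_conn} every proper vertex
is full. Every vertex is an end of a leg or a neighbor of a proper vertex, so
$Z=\emptyset$ by Step~2.

Thus $a_F$ is defined and positive. It is also less than $\pi$. This is clear
in a group with at least two corners, and in a group with a single corner $c$
we have $a_F(c)=a(c)$.

5.\ \textit{Consistent Orientation.}
By Step~4 each signed angle $\Arg\rho_F(c)$ has a well defined sign. Suppose
both signs occur at a vertex. Its tour has length $2\pi$ and moves in both
directions, so it has winding number zero. Then it lies in a closed half
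circle, although the vertex is full. Hence the sign is constant at each vertex.

In a group $g$ the signed angles add up to $\capa(g)$ modulo $2\pi$, and their
absolute values add up to $\capa(g)\le\pi$. So the sign is constant on $g$, and
it is positive if $\capa(g)<\pi$. By Lemma~\ref{l_conn} all signs are positive.
Each tile therefore turns left at every vertex, by an angle in $(0,\pi)$, and
by $2\pi$ in total. It is a strictly convex counterclockwise polygon.

6.\ \textit{No Overlap.}
Consider a point that lies on no edge of the drawing. The number of tiles
containing it is the sum of the winding numbers of their boundaries. All edges
except the sides of $P$ cancel in this sum. So the point is covered once if it
is in $P$, and not at all otherwise.

Extend $T_F$ to a map from the disk bounded by the outer cycle of $G^*$ to $P$,
using a homeomorphism for each tile. The two tiles at an inner edge lie on
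opposite sides of it. The angles add up to $2\pi$ around an inner vertex and to
$\theta_j$ at $u_j$. Hence the image of a neighborhood of any point is a
neighborhood in $P$. If two points had the same image, an open set would be
covered twice. So the drawing is plane.

The angle condition of Definition~\ref{d_temb} is (C$_g$) for $a_F$, and the
condition on the lengths holds with $r=|F|$.
\end{proof}

\subsection{Existence and Number of Solutions}

The system \eqref{eq:lin}--\eqref{eq:bd} is not linear, so its solvability
needs a separate argument. Let $B$ be the set of all black vertices and $W$ the
set of proper white vertices. Let $L\subseteq\RR^B$ be the space of solutions
of~\eqref{eq:lin} at the vertices of $W$. Put $k=\dim L$, and let
$\ell_j(f)=f(b_j)$ for $f\in L$.

A matching $\mu$ of $G$ is \emph{admissible} if it covers all proper vertices.
Let $I(\mu)$ be the set of indices $j$ such that either $t_j$ is white and
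$e_j\in\mu$, or $t_j$ is black and $e_j\notin\mu$. The next lemma is of a kind
that is standard for plane bipartite graphs~\cite{Post,Gal2}; we prove the
version we need. Besides Hall's theorem we use the Mendelsohn--Dulmage
theorem~\cite{LP}: if a set of black vertices and a set of white vertices can
each be covered by a matching, then one matching covers both.

\begin{lemma}\label{l_matroid}
If $G$ satisfies {\rm(C$_s$)}, then the following hold for all weights.
\begin{itemize}
\item[\rm(a)] The equations defining $L$ are independent, and
$\ell_1,\dots,\ell_N$ span the dual of $L$. The bases of the matroid $M$ of
these forms are the sets $I(\mu)$ with $\mu$ admissible.
\item[\rm(b)] The matroid $M$ is connected.
\item[\rm(c)] For every white corner $(b,w,b')$ the map
$f\mapsto(f(b),f(b'))$ from $L$ to $\RR^2$ is onto.
\end{itemize}
\end{lemma}
\begin{proof}
Let $A\subseteq B$ consist of ends of legs and, possibly, the two ends of one
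white corner. Suppose $G$ has a perfect matching between $W$ and
$B\setminus A$. We claim that the square submatrix of $K$ on
$W\times(B\setminus A)$ is invertible, so that restriction $L\to\RR^A$ is
bijective.

By Euler's formula, the Kasteleyn signs on a cycle of length $2m$ that encloses
$q$ vertices have product $(-1)^{m+1+q}$. Consider a cycle in the union of two
perfect matchings between $W$ and $B\setminus A$. It encloses no end of a leg.
Two vertices of $A$ on a common face lie on the same side of it. The enclosed
vertices outside $A$ are matched among themselves. So $q$ is even, and all
non-zero terms of the determinant have the same sign. This proves the claim.

After deleting the two ends of an edge, Hall's condition still holds for the
proper vertices of each color, by (C$_s$). By the Mendelsohn--Dulmage theorem
every edge lies in an admissible matching.

(a) If $\mu$ is admissible, then the black vertices not matched to $W$ are the
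$b_j$ with $j\in I(\mu)$, and these are distinct. By the claim the equations
are independent and the $\ell_j$ with $j\in I(\mu)$ form a basis. Conversely,
let $I$ be a basis. Then the submatrix on $W\times(B\setminus\{b_j:j\in I\})$
is invertible, so it supports a perfect matching. Adding the legs $e_j$ with
$j\in I$ and $t_j$ white gives an admissible $\mu$ with $I(\mu)=I$.

(b) The admissible matchings are the vertices of the polytope of all
$x\in\RR^E_{\ge0}$ that add up to one at each proper vertex, because $G$ is
bipartite. Their average is positive on every edge. Put $y_j=x(e_j)$ if $t_j$
is white and $y_j=1-x(e_j)$ otherwise. At a matching $\mu$, the vector $y$ is
the indicator of $I(\mu)$.

Start from the average and follow a path from $t_i$ to $t_j$. Add a small
$\varepsilon>0$ on the edges traversed from white to black and subtract it on
the others. We stay in the polytope, $y_i$ increases, $y_j$ decreases, and the
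other coordinates of $y$ are unchanged. So for every non-empty proper subset
$J$ of the indices, $|J\cap I|$ is not constant over the bases $I$. This means
that $M$ is connected.

(c) By (C$_s$) the set $W$ can be matched into $B\setminus\{b,b'\}$. The
vertices of $B\setminus\{b,b'\}$ that are not ends of legs can be matched into
$W$. Hence one matching between $W$ and $B\setminus\{b,b'\}$ covers both sets.
Apply the claim to the set $A$ of uncovered black vertices, which contains $b$
and $b'$.
\end{proof}

By (a), the matroid $M$ does not depend on the weights. It has rank
$k=|B|-|W|$. We define $\beta(G)$ to be its beta invariant,
\[
\beta(G)=(-1)^k\sum_{J\subseteq\{1,\dots,N\}}(-1)^{|J|}\max_\mu|J\cap I(\mu)| .
\]
Crapo~\cite{Crapo} proved that a connected matroid with at least two elements
has a positive beta invariant. Thus (C$_s$) implies $\beta(G)\ge1$. We use the
following result on hyperplane arrangements.

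\begin{theorem}[Varchenko~\cite{Var}, Orlik and Terao~\cite{OT}]\label{t_ot}
Let $\ell_1,\dots,\ell_N$ be non-zero linear forms spanning the dual of
$\CC^k$, and let $Y$ be the complement of their zero sets in
$\mathbb{P}^{k-1}(\CC)$. For all $p$ outside a proper algebraic subset of
$\{p\in\CC^N:\sum_jp_j=0\}$, the 1-form
\[
\eta_p=\sum_j p_j\,\frac{d\ell_j}{\ell_j}
\]
has only non-degenerate zeros on $Y$. Their number is the absolute value of the
Euler characteristic of $Y$, which is the beta invariant of the matroid of the
forms.
\end{theorem}

We apply this to the space $L\otimes\CC$. A polygon is \emph{generic} if its
vector of sides avoids the exceptional set. The side vectors of strictly convex
polygons form an open subset of the hyperplane $\sum_jp_j=0$. Flat vertices can
be removed by bending the sides slightly outwards. So every convex polygon is a
limit of generic strictly convex polygons.

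\begin{proposition}\label{p_crit}
If $G$ satisfies {\rm(C$_s$)}, then $F\mapsto[F|_B]$ is a bijection from the
Coulomb gauges with boundary $P$ to the zeros of $\eta_p$ on $Y$.
\end{proposition}
\begin{proof}
Let $f\in L\otimes\CC$ have $f(b_j)\ne0$ for all $j$, and put $y_j=p_j/f(b_j)$.
Then $[f]$ is a zero of $\eta_p$ if and only if the form
$h\mapsto\sum_jy_jh(b_j)$ on $\CC^B$ vanishes on $L\otimes\CC$. Equivalently,
this form is a linear combination of the equations defining $L$. In other words
there are numbers $F(w)$, $w\in W$, with
\[
\sum_{w\in W,\ w\sim b}K(bw)F(w)=\sum_{j:\ b_j=b}y_j\qquad\text{for all } b\in B .
\]
They are unique by Lemma~\ref{l_matroid}(a). For a black terminal $b=t_j$ the
displayed equation is~\eqref{eq:bd}. For a white terminal $t_j$,
equation~\eqref{eq:bd} amounts to setting $F(t_j)=-y_j/K(e_j)$. With these
values the displayed equation at a proper black vertex is~\eqref{eq:lin}.
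\end{proof}

\begin{proposition}\label{p_suff}
If $G$ satisfies {\rm(C$_s$)}, then $(G,P)$ has an angle assignment for every
strictly convex polygon $P$.
\end{proposition}
\begin{proof}
Let $\Theta=\{\theta\in(0,\pi)^N:\sum_j\theta_j=(N-2)\pi\}$. Each
$\theta\in\Theta$ is the angle vector of a strictly convex polygon, for example
of one circumscribed about a circle. Take a generic polygon close to it. By
Theorem~\ref{t_ot} and Proposition~\ref{p_crit} this polygon has a Coulomb
gauge $F$.

By Lemma~\ref{l_matroid}(c), applied to both colors, $F$ can be perturbed to a
nowhere zero solution $\Phi$ of~\eqref{eq:lin} for which no $\rho_\Phi(c)$ is
real. Since all tiles close up, the numbers $d_j(\Phi)$ add up to zero. So they
are the sides of a nearby strictly convex polygon. By~\eqref{eq:tour} and
Lemma~\ref{l_count}, $a_\Phi$ is an angle assignment for that polygon.

Hence the vectors admitting an angle assignment are dense in $\Theta$. They
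also form a convex set. As $\Theta$ is open in its affine hull, they fill all
of $\Theta$.
\end{proof}

To reach polygons that are not generic we have to keep the solutions from
escaping.

\begin{lemma}\label{l_compact}
Suppose $G$ satisfies {\rm(C$_s$)}, and fix the weights. Let $F_1,F_2,\dots$ be
the Coulomb gauges of t-embeddings in polygons that converge to a polygon $P$.
Then the points $[F_m|_B]$ lie in a compact subset of $Y$.
\end{lemma}
\begin{proof}
It suffices to bound the ratios $|F_m(b_i)/F_m(b_j)|$. Put $h_m=\log|F_m|$ on
black vertices and $h_m=-\log|F_m|$ on white vertices. The dual of an edge $bw$
has length $\nu(bw)\exp(h_m(b)-h_m(w))$. These lengths are bounded from above,
because each drawing lies in its polygon.

Suppose that a ratio is unbounded. Along a subsequence there is then a
partition $V=A\cup A'$, with $b_i\in A$ and $b_j\in A'$, such that
$\min_Ah_m-\max_{A'}h_m\to\infty$. For an edge between $A$ and $A'$ the length
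of the dual tends to $0$ or to $\infty$, hence to $0$. So no such edge is a
leg, and therefore $t_i\in A$ and $t_j\in A'$.

Consider the subgraph of $G^*$ formed by the duals of these edges. Its inner
vertices have even degree. The vertex $u_l$ has odd degree exactly when
$t_{l-1}$ and $t_l$ lie in different parts, which happens for some $l$. The
component of $u_l$ contains a second vertex of odd degree. Thus two distinct
boundary vertices are joined by a path whose length tends to $0$. This is
impossible, as the vertices of $P$ are distinct.
\end{proof}

\begin{theorem}\label{t_main}
For a convex polygon $P$ the following are equivalent.
\begin{itemize}
\item[\rm(i)] For some weights, $G$ has a t-embedding in $P$.
\item[\rm(ii)] There is an angle assignment for $(G,P)$.
\item[\rm(iii)] For all weights, $G$ has a t-embedding in $P$.
\end{itemize}
If they hold, then for all weights there are exactly $\beta(G)$ t-embeddings in
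$P$, each counted with its multiplicity as a zero of $\eta_p$. For generic $P$
all multiplicities are one.
\end{theorem}
\begin{proof}
The implications from (iii) to (i) and from (i) to (ii) are clear. Assume (ii)
and fix the weights. By Proposition~\ref{p_nec} condition (C$_s$) holds. By
Theorem~\ref{t_tutte} and Propositions~\ref{p_gauge} and~\ref{p_crit}, the
t-embeddings in $P$ correspond bijectively to the zeros of $\eta_p$. These form
an algebraic subset of the affine variety $Y$. It is compact by
Lemma~\ref{l_compact}, and hence finite.

Choose generic strictly convex polygons converging to $P$. The form of each has
$\beta(G)$ non-degenerate zeros. By Proposition~\ref{p_suff} and
Theorem~\ref{t_tutte} all of them are t-embeddings. By Lemma~\ref{l_compact}
they stay in a compact subset of $Y$, so eventually they all lie near zeros of
$\eta_p$. Under a small holomorphic perturbation, an isolated zero of
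multiplicity $m\ge1$ splits into $m$ zeros, counted with multiplicity. Hence
the multiplicities of the zeros of $\eta_p$ add up to $\beta(G)$. Since
$\beta(G)\ge1$, statement (iii) follows.
\end{proof}

Combining the theorem with Propositions~\ref{p_nec} and~\ref{p_suff} gives a
purely combinatorial criterion.

\begin{corollary}\label{c_strict}
If $G$ satisfies {\rm(C$_s$)}, then it has a t-embedding for all weights in
every strictly convex polygon. Otherwise it has no t-embedding, whatever the
weights and the polygon.
\end{corollary}

\section{Further Applications}\label{applications}

\textbf{Graphs with an Outer Cycle.}
In~\cite{KLRR,CLR1} one starts from a connected plane bipartite graph $G_0$
whose outer face is bounded by a cycle of length $2n$, and one draws its
augmented dual. In our terms this is $G^*$, where $G$ is obtained by attaching
one leg to each outer vertex of $G_0$. The next corollary answers the question
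left open in~\cite{KLRR}.

\begin{corollary}\label{c_klrr}
Let $G_0$ be a simple graph as above that has a perfect matching. Suppose that
every non-empty set $X$ of inner vertices of one color has at least $|X|+2$
neighbors. Then for all weights and every strictly convex $2n$-gon $P$ there is
a t-embedding in $P$, and every Coulomb gauge with boundary $P$ is one. Their
number is at most $\binom{2n-2}{n-1}$.

The bound is attained for generic $P$ if $G_0$ keeps a perfect matching
whenever equally many black and white outer vertices are deleted.
\end{corollary}
\begin{proof}
We check (C$_s$) for sets $X$ that contain outer vertices. If $X$ contains at
least two, then it has $|X|$ neighbors in $G_0$ and at least two neighbors that
are terminals. If it contains exactly one outer vertex $v$, then it has at
least $|X|+1$ neighbors in $G_0$. For $X=\{v\}$ these lie on the outer cycle,
and otherwise we apply the hypothesis to $X\setminus\{v\}$. The terminal of $v$
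is a further neighbor. So Proposition~\ref{p_suff} and Theorems~\ref{t_tutte}
and~\ref{t_main} apply, with $N=2n$ and $k=n$.

By Zaslavsky's theorem~\cite{Zas}, $\beta(G)$ is the number of bounded regions
cut out by the hyperplanes $\ell_j=0$, $j<N$, in the real affine space
$\ell_N=1$ of dimension $k-1$. This number is at most $\binom{N-2}{k-1}$, with
equality when every $k$-set is a basis of $M$. By Lemma~\ref{l_matroid}(a),
that is the case under the last hypothesis.
\end{proof}

By Corollary~\ref{c_strict} the hypothesis on inner vertices cannot be
weakened. For $n=2$ the bound is two, in agreement with~\cite{KLRR}. The
hexagonal prism, drawn with a hexagon as its outer face, satisfies all the
hypotheses. So it has six t-embeddings in a generic convex hexagon.

\medskip
\textbf{The Role of Convexity.}
Let $G_0$ be a cycle of length $2n$. Then $G^*$ is a wheel, and a drawing is
given by the position $z$ of its center. The Coulomb gauges correspond to the
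roots of
\[
\prod_{j\text{ even}}(z-P_j)+\xi\prod_{j\text{ odd}}(z-P_j)=0,
\]
where $\xi>0$ is the alternating product of the weights. For strictly convex
$P$ each root is a t-embedding, and $\beta(G)=n$.

Now let $n=2$ and let $P$ have a reflex angle at $P_2$. As $\xi\to\infty$ the
two roots tend to $P_1$ and $P_3$. But $P_1$ lies strictly on the outer side of
the line through $P_2P_3$, and $P_3$ lies strictly on the outer side of the
line through $P_1P_2$. So for large $\xi$ both drawings contain a reversed
triangle, and there is no t-embedding in $P$.

\medskip
\textbf{Flat Vertices and Crease Patterns.}
With flat vertices, (C$_s$) is no longer sufficient. For instance, an inner
edge of $G^*$ cannot join two vertices on one straight piece of the boundary.
Still, the only thing that matters about $P$ is which of its vertices are flat.

\begin{proposition}\label{p_flat}
Let $P$ and $P'$ be convex polygons such that $P_j$ is flat whenever $P'_j$ is
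flat. If $(G,P)$ has an angle assignment, then so has $(G,P')$. Given $G$ and
the set of flat vertices, the existence of a t-embedding can be decided in
polynomial time.
\end{proposition}
\begin{proof}
Let $\theta$ and $\theta'$ be the two angle vectors, and let $a$ be an angle
assignment for $\theta$. By Propositions~\ref{p_nec} and~\ref{p_suff}, every
vector in $\Theta$ has an angle assignment. For small $\varepsilon>0$ the
vector $\theta''=\theta'+\varepsilon(\theta'-\theta)$ lies in the closure of
$\Theta$. By compactness, (C$_v$) and (C$_g$) have a solution $a''$ for
$\theta''$ with values in $[0,\pi]$. Then $(a''+\varepsilon a)/(1+\varepsilon)$
is an angle assignment for $\theta'$.

If $q$ vertices are not flat, we may therefore give each of them the angle
$(1-2/q)\pi$. After division by $\pi$, the existence of an angle assignment is
a linear program with small rational coefficients. Now use
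Theorem~\ref{t_main}.
\end{proof}

A \emph{locally flat crease pattern} on a convex polygonal sheet is a plane
straight line graph whose outer cycle is the boundary of the sheet and which
has the following two properties. Every boundary vertex is a vertex of the
sheet or the end of a crease. Every inner vertex has even degree at least four,
and the alternating sum of its angles is zero (Kawasaki's condition). The order
of the layers of paper is not considered here. Eppstein~\cite{Epp} studied
which graphs occur as crease patterns. He characterized the trees and proved
connectivity conditions for unbounded sheets.

\begin{corollary}\label{c_origami}
Let $\Gamma$ be a plane graph bounded by a cycle on which $q\ge3$ vertices are
marked. One can decide in polynomial time whether $\Gamma$ can be drawn as a
locally flat crease pattern on a strictly convex $q$-gon whose vertices are the
marked ones. If so, it can be drawn in this way on every such $q$-gon, with the
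other boundary vertices prescribed arbitrarily, in their order, along the
sides.
\end{corollary}
\begin{proof}
In a locally flat crease pattern all angles of bounded faces are less than
$\pi$, so these faces are strictly convex. They can be 2-colored, since the
inner degrees are even. Hence $\Gamma=G^*$ for a graph $G$ as in
Section~\ref{intro}, and this condition is easy to test. If it holds, the
crease patterns with graph $\Gamma$ are exactly the t-embeddings of $G$ for all
possible weights. Apply Theorem~\ref{t_main} and Proposition~\ref{p_flat}.
\end{proof}

\section{Conclusion and Open Problems}\label{conclusion}

In a convex polygon, t-embeddings behave much like Tutte drawings. Their
existence is a combinatorial matter, the weights are free, and each solution of
the equations is plane. The difference is that there are $\beta(G)$ solutions
in place of one.

Our existence proof does not give an efficient construction, and the solutions
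are in general irrational. Can one t-embedding in a given convex polygon be
approximated in time polynomial in the size of the input and the number of
digits required?

For non-convex polygons the count in Lemma~\ref{l_count} is no longer tight,
and existence can depend on the weights. It would be interesting to describe,
for a given graph, the polygons in which it has a t-embedding for all weights.

\end{document}
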